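\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hor}{\operatorname{hor}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
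\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Sen theory for arbitrary actions on valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berger and Colmez showed that the semilinear representations of the Galois group
of a $p$-adic Lie extension of a local field are generated by their locally
analytic vectors. We prove the same for every continuous action of a $p$-adic
Lie group on a complete valued field of finite dimension, in characteristic $0$
or $p$. The action need not be of Galois type and no traces are assumed. Locally
analytic vectors are automatically dense, and higher locally analytic vectors
vanish. We also show that the theorem fails in infinite dimension.
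\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Galois actions}
Let $L$ be a field, complete for a nontrivial real valuation $v$ with residue
characteristic $p$. We normalize $v$ so that $v(p)=1$ if $L$ has characteristic
$0$. Let $G$ be a $p$-adic Lie group acting continuously on $L$ by isometric
automorphisms. By a \emph{representation} we mean a finite dimensional
$L$-vector space $W$ with a continuous semilinear action of $G$. We write
$W^\la$ for its locally analytic vectors and $\mathrm{R}^q_\la W$ for its higher
locally analytic vectors (\S\ref{ssfun}). In characteristic $p$, the elements of
$W^\la$ are the super-H\"older vectors of Berger and Rozensztajn \cite{BR}.

The following result is th.~1.7 of \cite{BC16}. In dimension $1$ it goes back to
Tate \cite{Ta} and Sen \cite{Sen}.

\begin{theo}[Berger--Colmez]\label{thBC}
Let $K$ be a finite extension of $\Qp$, let $K_\infty/K$ be an infinitely
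ramified Galois extension with group $G$, and let $L=\hat K_\infty$. Then
$L\otimes_{L^\la}W^\la=W$ for every representation $W$.
\end{theo}

\begin{rema}
(i) In this situation one also has $\mathrm{R}^q_\la W=0$ for $q\geq1$. See Gao,
Porat and Poyeton \cite[th.~2.1]{GPP}, who follow Pan \cite{Pan} and Porat
\cite{Po1}.

(ii) Other actions have been treated under versions of the Tate--Sen axioms of
\cite{BC08}, which postulate normalized traces. This is the setting of
geometric Sen theory \cite{Pan,RC}. It is also that of \cite{Po2}, where
characteristic $p$ is allowed and the vanishing is proved when
$\operatorname{Lie}G$ is abelian.

(iii) Ansch\"utz, Le Bras, Rodr\'iguez Camargo and Scholze \cite[\S5]{ALRS}
consider arbitrary continuous actions on Berkovich spaces. Their decompletion of
perfect complexes requires a hypothesis that includes the vanishing of higher
locally analytic vectors, and they check it in their examples by means of traces.
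\end{rema}

\subsection{Arbitrary actions}
For a general action there is no tower of fixed fields, no ramification theory
and no cyclotomic extension to compare with. It is not even clear that $L$ has a
locally analytic vector which is not invariant. We show that a bound on the size
of $L$ replaces all of this.

\begin{defi}\label{deffd}
The field $L$ has \emph{finite dimension} if there is a closed subfield $F$ of
$L^G$, with Frobenius surjective on $\OO_F/p$, such that $L$ embeds over $F$ in
the completed algebraic closure of a finitely generated valued extension of $F$.
\end{defi}

One can take for $F$ the field $\Qp$ or $\Fp$, the field $W(k)[1/p]$ with $k$
perfect, or a perfectoid field. For $F=\Qp$ or $\Fp$ the condition does not
involve the action at all. Our main result, proved in \S\S\ref{secsen}--\ref{secone},
is the following.

\begin{theo}\label{thA}
Let $G$ be any $p$-adic Lie group acting continuously on a field $L$ of finite
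dimension, and let $W$ be a representation.

{\rm (i)} $W^\la$ is dense in $W$. In particular $L^\la$ is dense in $L$.

{\rm (ii)} The map $L\otimes_{L^\la}W^\la\to W$ is an isomorphism.

{\rm (iii)} $\mathrm{R}^q_\la W=0$ for all $q\geq1$.
\end{theo}

\begin{rema}
(i) Th.~\ref{thBC} follows, since $\hat K_\infty\subset\Cp$. The resulting proof
uses neither ramification groups nor Tate's traces.

(ii) Let $L$ be any closed subfield of the completed algebraic closure of
$\Qp(t_1,\dots,t_r)$ or of $\Fp(t_1,\dots,t_r)$, for any valuation as above. Let
$\gamma$ be an isometric automorphism of $L$ such that $\gamma^{p^n}x\to x$ for
every $x$. The theorem says that $a\mapsto\gamma^ax$ is then locally analytic on
$\Zp$ for a dense set of $x$.

(iii) In characteristic $0$, for $G$ compact, (iii) and the comparison theorems
of \cite{RJRC} give $H^q(G,W)=H^q(\operatorname{Lie}G,W^\la)^G$.

(iv) It matters that $L$ is a field. Qiu and Yu \cite{QY} construct an affinoid
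perfectoid $\Zp^2$-torsor over a curve for which the analogue of (ii) fails.
\end{rema}

\subsection{Fields of infinite dimension}
The hypothesis on $L$ cannot be dropped, and it cannot be replaced by the
density of $L^\la$ (\S\ref{secex}).

\begin{theo}\label{thB}
There are a complete valued extension $L$ of $\Cp$, with a continuous
$\Cp$-linear action of $\Zp$, and a representation $W$ of dimension $1$, such
that $L^\la$ is dense in $L$ and $W^\la=0$.
\end{theo}

We have not determined whether the condition on $\OO_F/p$ can be removed from
def.~\ref{deffd}. It is used only in lem.~\ref{count}.

\subsection{\'Etale directions and Tate directions}
Here is the idea of the proof for $G=\gamma^{\Zp}$. Put $T=\gamma-1$ and let
$\lambda$ be the generic point of a disc. If $T$ has an approximate eigenvector
with eigenvalue $\lambda$, its logarithmic derivative in $\lambda$ gives an
approximate solution of $Tz=1$, and $L$ behaves like an unramified extension. If
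not, $T-\lambda$ is bounded below. In a suitable limit, the approximately
analytic elements then form a field $\FF$ of characteristic $p$, and finite
dimension gives $[\FF:\FF^p]<\infty$. As $T$ is nearly linear over high powers
of $\FF$, the operator $T-\lambda$ is bijective. This replaces Tate's traces.

The same bound on $[\FF:\FF^p]$ shows that $\FF$ changes only a bounded number
of times when the precision of the approximation is doubled. Because of this,
the losses at the successive radii of analyticity are summable.

Several ingredients are borrowed. Summing small losses over all levels is the
pattern of Tate's argument \cite{Ta}. Expanding in powers of approximate
coordinates comes from \cite[\S4]{BC16}. The use of cohomology with analytic
functions as coefficients follows \cite{Pan,RJRC,Po2}. The filtrations and the
resolution of \S\ref{secrap} are those of Lazard \cite{La} and of Schneider and
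Teitelbaum \cite{ST}. Ultraproducts are a standard tool in the model theory of
perfectoid fields, see for instance \cite{Ka}.

\section{Background and first lemmas}\label{secrap}

Bold letters denote multi-indices. We write $|\bk|=\sum k_i$, and $\one_i$ for
the $i$-th basis vector. A term whose index has a negative entry is $0$.

\subsection{Gauss extensions and ultraproducts}\label{ssgauss}
If $K$ is a complete valued field with an action of $G$, let $K_X$ be the
completion of $K(X)$ for the Gauss valuation, with $X$ fixed by $G$. It embeds
isometrically in the ring of series $\sum_{i\in\mathbf Z}a_iX^i$ with bounded
coefficients such that $a_i\to0$ as $i\to-\infty$. The coefficient maps
$K_X\to K$, and the divided derivatives $\partial^{[m]}:K_X\to K_X$, are
$K$-linear, commute with $G$ and do not decrease valuations. If $K$ has finite
dimension, so does $K_X$.

In the same way we can adjoin to $L$ an invariant variable $\pi$ of valuation
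$1$, together with all its roots, and complete. The resulting field $L'$ has
finite dimension if $L$ does, and the constant term makes $W$ an equivariant
direct summand of $L'\otimes_LW$. So (i) and (iii) of th.~\ref{thA} for $L'$
imply the same for $L$. \emph{Until \S\ref{secex}, we assume that $L$ has finite
dimension and that $L^G$ contains compatible powers $\pi^r$, $r\in\mathbf Q$,
with $v(\pi)=1$.} Put $\oo=\OO_{L^G}$. Exponents of $\pi$ are rational (bounds
are rounded up if needed), and \emph{almost zero} means killed by $\pi^r$ for
all $r>0$.

Fix a nonprincipal ultrafilter on $\NN$. Limits in $n$ are taken along it, and
``for most $n$'' refers to it. The \emph{ultraproduct} of valued rings
$(M_n,v_n)$ is the ring of sequences with $v_n(x_n)$ bounded below, modulo those
with $v_n(x_n)\to\infty$. It is complete for $\lim v_n$, and it is a valued
field if the $M_n$ are.

\subsection{Analytic functions}\label{ssfun}
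We may assume that $G$ is uniform, with basis $\gamma_1,\dots,\gamma_d$. We use
the following facts from \cite{DDMS}. The group $G_\kappa=G^{p^\kappa}$ is
uniform with basis $g_i=\gamma_i^{p^\kappa}$. We have
$[G_\kappa,G_{\kappa'}]\subset G_{\kappa+\kappa'}$, and the elements of
$G_{\kappa+m}$ are the $p^m$-th powers of those of $G_\kappa$. Put $T_i=g_i-1$.
The ordered monomials $T^\bk=T_1^{k_1}\cdots T_d^{k_d}$ form a topological basis
of $\Lambda=\Zp[\![G_\kappa]\!]$. If $\mm$ is the maximal ideal of $\Lambda/p$,
then $\operatorname{gr}_\mm(\Lambda/p)=\Fp[T_1,\dots,T_d]$. These facts imply that
\begin{equation}\label{comm}
[T_i^{p^m},T_j]\in\mm^{p^{\kappa+m}}\quad\text{in }\Lambda/p .
\end{equation}

A \emph{weight} is an element $\bw$ of $\mathbf Q_{>0}^d$. It is
\emph{admissible} for $G_\kappa$ if
\[ \sigma=\sigma(\bw)=\min(1/2,\,p^\kappa\min w_i)-2\max w_i \]
is positive. For fixed $\bw$, we have $\sigma(\eps\bw)/\eps\to\infty$ when
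$\kappa\to\infty$ and $\eps\to0$.

\begin{lemm}\label{filt}
Let $\bw$ be admissible, let $t\in\{1,2\}$, and let $F^s\subset\Lambda$ be the
closed span of the $p^aT^\bk$ with $a+t\bw\cdot\bk\geq s$. Then
$F^sF^{s'}\subset F^{s+s'}$, and
$T^\bk T^\bl-T^{\bk+\bl}\in F^{t\bw\cdot(\bk+\bl)+\sigma}$.
\end{lemm}

\begin{proof}
Define $\tilde F^s$ in the same way, using all words in the $T_i$. This
filtration is multiplicative. By \eqref{comm}, reordering a word of weight $s$
changes it by an element of $\tilde F^{s+\sigma}$. Successive approximation
gives $\tilde F^s=F^s$.
\end{proof}

Let $W$ be a Banach space on which $G_\kappa$ acts continuously by isometries. A
continuous function $f:G_\kappa\to W$ extends to $\Lambda$, and the $f(T^\bk)$
are its Mahler coefficients. Let $\CC_\bw(W)$ be the space of those $f$ for which
$f_\bk=\pi^{-\bw\cdot\bk}f(T^\bk)$ tends to $0$. For such an $f$, and for
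$x\in W$, put
\[ v_\bw(f)=\inf v(f_\bk),\qquad v_\bw(x)=\inf\big(v(T^\bk x)-\bw\cdot\bk\big). \]
We write $v_\eta$ if all the $w_i$ are equal to $\eta$. A vector $x$ is
\emph{locally analytic} if $v_\bw(x)>-\infty$ for some $\kappa$ and $\bw$. In
characteristic $0$ this is the usual notion, by Amice's theorem \cite{Am}. If $W$
is a field, the Leibniz formula for finite differences shows that $v_\bw$ is
submultiplicative. By induction on $\bk$, it also shows that $v_\bw(x^{-1})=0$
if $v_\bw(x)=v(x)=0$.

Suppose that $\bw$ is admissible. We use two commuting actions on functions,
\[ (g*f)(h)=g(f(g^{-1}h))\qquad\text{and}\qquad(gf)(h)=f(hg). \]
Invariants and cohomology refer to the first one. The invariant functions are
the orbit maps, and
$\mathrm{R}^q_\la W=\varinjlim H^q(G_\kappa,\CC_\bw(W))$, the limit being over
$\bw\to0$ and $\kappa\to\infty$. The operators $T_i$ and $S_i=\pi^{-w_i}T_i$ on
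functions refer to the second action, so that $f_\bk=(S^\bk f)(1)$. We have
\begin{equation}\label{shift}
(S_if)_\bk=f_{\bk+\one_i}+\sum_\bl c_{\bk,\bl}\,\pi^{\bw\cdot(\bl-\bk-\one_i)}f_\bl ,
\end{equation}
with $c_{\bk,\bl}\in\Zp$ independent of $\bw$. By lem.~\ref{filt} with $t=1$,
the coefficient of $f_\bl$ in the sum has valuation $\geq\sigma$. By the case
$t=2$, this valuation is also at least $\bw\cdot(\bk+\one_i-\bl)$ and at least
$v_p(c_{\bk,\bl})/2$. The same holds for left translation. We deduce the
following.

\quad$\bullet$ Both actions preserve $\CC_\bw(W)$, and are continuous and isometric.

\quad$\bullet$ Modulo $\pi^\sigma$, left or right translation by $g_i$ is
$1+\pi^{w_i}X_i$, where $(X_if)_\bk=f_{\bk+\one_i}$.

\quad$\bullet$ Modulo $\pi^{1/2}$, only the $c_{\bk,\bl}$ that are units
contribute to \eqref{shift}, through their classes in $\Fp$. For given $\bl$
there are finitely many of them.

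\subsection{Cohomology}
Let $\CC_\bw$ be the unit ball of $\CC_\bw(L^G)$. It is a topologically free
$\oo$-module. Let $M$ be a discrete $\oo[G_\kappa]$-module killed by $\pi$. We say
that $M$ is \emph{$(\bu,c)$-acyclic} if $\pi^c$ kills
$H^q(G_\kappa,\CC_\bu\otimes_\oo M)$ for all $q\geq1$. In an extension the
constants $c$ add up.

\begin{lemm}\label{koszul}
If $\kappa\geq2$ and $\mm^{p^\kappa-1}M=0$, then $H^*(G_\kappa,M)$ is computed by
the Koszul complex of the commuting operators $T_1,\dots,T_d$ on $M$.
\end{lemm}

\begin{proof}
Let $P_q=(\Lambda/p)\otimes\wedge^q\Fp^d$, and let $\delta:P_q\to P_{q-1}$ be
given by the Koszul formula. By \eqref{comm}, $\delta^2\equiv0$ modulo
$\mm^{p^\kappa}$. We construct differentials $\mathrm d_q\equiv\delta$ modulo
$\mm^{p^\kappa-1}$, starting from the augmentation $\mathrm d_0$ and
$\mathrm d_1=\delta$. If $\mathrm d_{q-1}\mathrm d_q=0$, the exactness of the
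graded Koszul complex shows that $\mathrm d_q$ maps $\mm^aP_q$ onto
$\ker\mathrm d_{q-1}\cap\mm^{a+1}P_{q-1}$. For a basis vector $e$ of $P_{q+1}$ we
can therefore write $\mathrm d_q\delta e=\mathrm d_qy$ with
$y\in\mm^{p^\kappa-1}P_q$, and set $\mathrm d_{q+1}e=\delta e-y$. This gives a
free resolution of $\Fp$, to which we apply $\operatorname{Hom}(-,M)$.
\end{proof}

\begin{lemm}\label{sections}
Let $\phi_1,\dots,\phi_r$ be commuting endomorphisms of an $\oo$-module. Suppose
that $\phi_j\psi_j=\pi^c$, where $\psi_j$ is an endomorphism that commutes with
$\phi_i$ for $i\neq j$. Then $\pi^{rc}$ kills the Koszul cohomology of the
$\phi_j$ in positive degrees.
\end{lemm}

\begin{proof}
Let $H^q$ be the Koszul cohomology of $\phi_2,\dots,\phi_r$. That of
$\phi_1,\dots,\phi_r$ in degree $q$ is an extension of a submodule of $H^q$ by
$H^{q-1}/\phi_1H^{q-1}$. The latter is killed by $\pi^c$, because $\psi_1$ acts on
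$H^{q-1}$. We conclude by induction on $r$.
\end{proof}

\begin{lemm}\label{radius}
Let $\bu$ and $\bu'$ be admissible, with $u'_i>u_i$ for all $i$. Let $M$ be
$(\bu,c)$-acyclic, let $M'=(\CC_\bu\otimes M)^{G_\kappa}$, and let $M'\to M$ be
evaluation at $1$. Then $\pi^{dc}$ kills the cokernel of
$H^q(G_\kappa,\CC_{\bu'}\otimes M')\to H^q(G_\kappa,\CC_{\bu'}\otimes M)$.
\end{lemm}

\begin{proof}
We may assume that $q\leq d$. Let $G_\kappa\times G_\kappa$ act on
$Z=\CC_\bu\otimes\CC_{\bu'}\otimes M$ by
$((g,g')f)(h,h')=g(f(g^{-1}hg',g'^{-1}h'))$. Left translation by $T^\bk$ is
divisible by $\pi^{\bu'\cdot\bk}$ on $\CC_{\bu'}$, so $f\mapsto f(hh')$ maps
$\CC_{\bu'}\otimes M$ to $Z$. This map is equivariant for the first factor, and
its image is fixed by the second. Setting $h=1$ gives a retraction, which is
equivariant for the diagonal. Hence
$H^q(G_\kappa\times G_\kappa,Z)\to H^q(G_\kappa,\CC_{\bu'}\otimes M)$ is onto. By
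the Hochschild--Serre spectral sequence for the first factor, the inflation map
from $H^q(G_\kappa,\CC_{\bu'}\otimes M')$ to $H^q(G_\kappa\times G_\kappa,Z)$ has
cokernel killed by $\pi^{qc}$.
\end{proof}

\subsection{Fields of finite dimension}
The hypothesis on $L$ enters through the next lemma only.

\begin{lemm}\label{count}
Let $K$ be $L$ or $L_X$. There is an integer $r_K$ with the following property.
Let $u_1,\dots,u_m\in\OO_K$, let $0<\eps<1/2$, and let $\Sigma$ be a subset of
$\OO_K$ containing $\OO_{K^G}$. Suppose that for all $y_1,\dots,y_m\in\Sigma$ with
$\min v(y_a)\leq\eps$, the element $x=\sum u_ay_a^p$ satisfies
\[ v(x)\leq1/2\qquad\text{and}\qquad K^Gx\cap\OO_K\subset\Sigma . \]
Then $m\leq p^{r_K}$.
\end{lemm}

\begin{proof}
Embed $K$ in the completed algebraic closure $\mathbf C$ of $F(t_1,\dots,t_r)$.
Let $\mathbf C^\flat$ be the tilt of $\mathbf C$ \cite[\S3]{Sc}, which is
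$\mathbf C$ itself in characteristic $p$. The $b\in\mathbf C^\flat$ such that all
the $(b^{1/p^i})^\sharp$ lie in $K^G$ form a perfect field $k$, with dense value
group.

Let $\Omega$ be the algebraic closure in $\mathbf C^\flat$ of
$k(p^\flat,t_1^\flat,\dots,t_r^\flat)$. We claim that it is dense. This is clear
in characteristic $p$. In characteristic $0$, the closure of $\Omega$ is the tilt
of a complete algebraically closed subfield of $\mathbf C$. That subfield contains
the $t_i$. It also contains $F$, since by hypothesis each element of $\OO_F$ is
congruent modulo $p$ to some $b^\sharp\in\OO_F$ with $b\in k$. So it is
$\mathbf C$. Let $r_K$ be the transcendence degree of $\Omega$ over $k$.

Choose $\tilde u_a\in\Omega$ with $\tilde u_a^\sharp\equiv u_a$ modulo $\pi$.
Define $k$-subspaces of $\Omega$ by $U_0=k$ and $U_{i+1}=\sum_a\tilde u_aU_i^p$.
We show by induction that this sum is direct, and that
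$y^\sharp\in\Sigma+\pi^{1/2}\OO_{\mathbf C}$ for every $y\in U_i$ with $v(y)\geq0$.

Let $\tilde x=\sum\tilde u_a\tilde y_a^p$, with $\tilde y_a\in U_i$ not all zero.
After scaling by $k^\times$ we have $0\leq\min v(\tilde y_a)\leq\eps$. Choose
$y_a\in\Sigma$ congruent to $\tilde y_a^\sharp$ modulo $\pi^{1/2}$, and put
$x=\sum u_ay_a^p$. Then $\tilde x^\sharp\equiv x$ modulo $\pi$, so
$v(\tilde x)=v(x)\leq1/2$ and $\tilde x\neq0$. If $b\in k$ and $v(b\tilde x)\geq0$,
then $(b\tilde x)^\sharp$ is congruent modulo $\pi^{1/2}$ to
$b^\sharp x\in\Sigma$. This completes the induction.

Thus $\dim_kU_i=m^i$. But $U_i$ consists of polynomials of degree $\leq p^i$ in
the $\tilde u_a$, and these span a space of dimension $O(p^{ir_K})$.
\end{proof}

\section{Sen theory for an arbitrary action}\label{secsen}

In this section we deduce th.~\ref{thA} from a statement about a single radius of
analyticity. For $\bw$ admissible, put
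\[ R(\bw)=(\CC_\bw\otimes\OO_L/\pi^{1/2})^{G_\kappa}. \]
This is a ring on which $G_\kappa$ acts by right translation, and evaluation at
$1$ is an equivariant map $R(\bw)\to\OO_L/\pi^{1/2}$. Its elements are not known,
at this stage, to lift to analytic vectors of $L$.

\begin{theo}\label{onescale}
There are weights $\bw$ and $\bu$, with $u_i\geq2w_i$ for all $i$, and a constant
$B$, such that $R(\eps\bw)$ is $(\eps\bu,B\eps\log(1/\eps))$-acyclic for all
$\kappa\geq B$ and all rational $\eps$ with $0<\eps\leq1/B$.
\end{theo}

The proof occupies \S\S\ref{secet}--\ref{secone}.

\begin{coro}\label{modpi}
If $\kappa\geq B$ and $\eps$ is small enough, then $\OO_L/\pi^{1/2}$ is
$(\eps\bu,1/4)$-acyclic.
\end{coro}

\begin{proof}
Put $\eps_m=2^{-m}\eps$ and $c_m=B\eps_m\log(1/\eps_m)$. Fix $q\geq1$, and let
$H_m$ be the image of $H^q(G_\kappa,\CC_{\eps\bu}\otimes R(\eps_m\bw))$ in
$H=H^q(G_\kappa,\CC_{\eps\bu}\otimes\OO_L/\pi^{1/2})$. Then $\pi^{c_0}H_0=0$.

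For $m\geq1$, apply lem.~\ref{radius} to $M=R(\eps_m\bw)$ and to the weights
$\eps_m\bu$ and $\eps\bu$. The map $M'\to\OO_L/\pi^{1/2}$ factors through
$R(\eps_m\bu)$, hence through $R(\eps_{m-1}\bw)$. So
$\pi^{dc_m}H_m\subset H_{m-1}$.

By Mahler's theorem, $\varinjlim_m\CC_{\eps_m\bw}\otimes\OO_L/\pi^{1/2}$ is almost
isomorphic to the module of locally constant functions
$G_\kappa\to\OO_L/\pi^{1/2}$. Hence $\varinjlim R(\eps_m\bw)\to\OO_L/\pi^{1/2}$ is
an almost isomorphism, and $H/\bigcup H_m$ is almost zero. It remains to note that
$\sum c_m\to0$ when $\eps\to0$.
\end{proof}

\begin{proof}[Proof of th.~\ref{thA}]
Let $W^+$ be the $\OO_L$-span of a basis of $W$, and let $x\in W^+$. Take
$\kappa\geq B$ so large that $G_\kappa$ fixes $x$ and the basis modulo
$\pi^{1/2}W^+$, and take $\eps$ small. Let $M$ be the unit ball of
$\CC_{\eps\bu}(W)$.

Let $z$ be a continuous cocycle of positive degree with values in $M$. By
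cor.~\ref{modpi} we can write $\pi^{1/4}z=\mathrm db+\pi^{1/2}z'$, and $z'$ is
again a cocycle. Iterating, we see that $\pi^{1/4}$ kills $H^q(G_\kappa,M)$ for
$q\geq1$. This proves (iii).

The constant function $x$ satisfies $\mathrm dx=\pi^{1/2}z$ for a cocycle $z$. If
$\pi^{1/4}z=\mathrm db$, then $x-\pi^{1/4}b$ is invariant. It is therefore the
orbit map of a locally analytic vector congruent to $x$ modulo $\pi^{1/4}$. As
$W^\la$ is an $L^G$-vector space, (i) follows.

By (i), $W$ has a basis of locally analytic vectors. Such a basis is a basis of
$W^\la$ over the field $L^\la$, by \cite[prop.~2.3 and lem.~2.5]{BC16}, or by
\cite[\S2.2]{Po2} in characteristic $p$. This deduction does not use $\pi$, and
gives (ii) for the original field.
\end{proof}

\section{\'Etale directions}\label{secet}

In this section we single out a set $I$ of directions along which $L$ has
coordinates, and we show that the other directions have no generic eigenvector.

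\subsection{Limit fields}
A \emph{limit} is a sequence $(\kappa_n,\eps_n)$ with $\kappa_n\to\infty$ and
$\eps_n\to0$. If $K$ is $L$ or an iterated Gauss extension of $L$, its \emph{limit
field} is the ultraproduct of the $(K,v/\eps_n)$. It has characteristic $p$, and it
carries the automorphisms $g_i=(\gamma_i^{p^{\kappa_n}})_n$ and the operators
$T_i=g_i-1$.

An element $x$ of a limit field is \emph{analytic} if $v_\eta(x)>-\infty$ for some
$\eta>0$. The left ideal $\mm^a$ is generated by the $T^\bk$ with $|\bk|=a$. So,
by \eqref{comm}, the $T_i$ preserve the analytic elements and commute on them. The
inverse of an analytic $x\neq0$ is analytic. Indeed the $g_i$ commute on the orbit
of $x^{-1}$, and $T_i^{p^a}=g_i^{p^a}-1$ gives
$v(T_i^{p^a}x^{-1})=v(T_i^{p^a}x)-2v(x)$.

\begin{defi}\label{defet}
A subset $I$ of $\{1,\dots,d\}$ is \emph{\'etale} if some limit field of $L$
contains elements $z_\bk$, $\bk\in\NN^I$, such that for some $\eta,A>0$,
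\[ z_0=1,\qquad T_iz_\bk=z_{\bk-\one_i}\ \ (i\in I),\qquad
v_\eta(z_\bk)\geq-A(1+|\bk|). \]
\end{defi}

The empty set is \'etale. \emph{We fix a maximal \'etale set $I$, and call $J$ its
complement.} We take $\eta\leq1$ rational and $A$ an integer, and we define the
weight $\bw$ by
\[ w_i=1\ \ (i\in I),\qquad w_j=\frac{\eta}{2p(A+1)}\ \ (j\in J). \]

Families $(z_\bk)$ will come from eigenvectors, in the following way. Let $K$ be
an iterated Gauss extension of $L$. Choose some of its variables $X_i$, and put
$\lambda_i=a_iX_i$, where $a_i$ is a positive power of $\pi$. The Taylor expansion
\[ \tau(x)=\sum_\bk a^{-\bk}(1+\lambda)^\bk\,\partial^{[\bk]}x\cdot Y^\bk \]
is an equivariant ring homomorphism $K\to K[\![Y]\!]$, and
$\tau(1+\lambda_i)=(1+\lambda_i)(1+Y_i)$. For $x\neq0$, let $z_\bk(x)\in L$ be the
constant term of the coefficient of $Y^\bk$ in $\tau(x)/x$. This construction
passes to ultraproducts. We have $z_0(x)=1$ and, for every weight $\bt$,
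\begin{equation}\label{zbound}
v_\bt(z_\bk(x))\geq v_\bt(x)+v_\bt(x^{-1})-v(a^\bk).
\end{equation}
If $g_ix=(1+\lambda_i)(1+e)x$, then
\begin{equation}\label{zrel}
g_i\Big(\frac{\tau(x)}x\Big)=(1+Y_i)\,\frac{\tau(x)}x\cdot\frac{\tau(1+e)}{1+e}.
\end{equation}
In particular $T_iz_\bk(x)=z_{\bk-\one_i}(x)$ if $e=0$.

\subsection{Coordinates at every radius}
Def.~\ref{defet} involves one sequence of groups and radii. We now obtain
coordinates for all of them, with a precision that does not depend on the radius.

\begin{prop}\label{coord}
There is $\kappa_0$ with the following property. Let $\kappa\geq\kappa_0$, let
$\eps\bw$ be admissible, and let $m\in\NN$ and $\delta>0$. Then there are
$\zeta_\bk\in R(\eps\bw)$, for $\bk\in\NN^I$ with $|\bk|\leq m$, such that
$\zeta_0=\pi^\delta$ and such that the functions $S_i\zeta_\bk$ and
$\zeta_{\bk-\one_i}$ are congruent modulo $\pi^{\sigma(\eps\bw)}$ for $i\in I$.
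\end{prop}

\begin{proof}
We may assume that $I\neq\emptyset$. Let $(\kappa_n,\eps_n)$ and $(z_\bk)$ be as in
def.~\ref{defet}. In this proof $\Lambda$ and the $T_i$ refer to the fixed group
$G_\kappa$. Let $\bt=\theta\eps\bw$, with $\theta>1$ rational and close to $1$.

\emph{Step 1: a minimum far from the boundary.} Put $Q=p^{\kappa_n-\kappa}$.
Choose a power $\nu=\nu_n$ of $p$ such that the weight $\bt'=Q\bt/(\nu\eps_n)$
satisfies $A+1\leq t'_i\leq p(A+1)$ for $i\in I$. Then
$\eta/2p\leq t'_j\leq\eta/2$ for $j\in J$. Moreover $|\bt'|\leq b$, where
$b=dp(A+1)$, and $\nu\eps_n\to\infty$.

In this step we use the valuation $v_n=v/\eps_n$. As $v_n(p)\to\infty$, we can
compute in $\Lambda/p$, where $T_i^Q=\gamma_i^{p^{\kappa_n}}-1$. Let $F^s$ be the
filtration of $\Lambda/p$ for which $T_i$ has weight $t_i'/Q$. Up to scaling, it is
the image of the filtration of lem.~\ref{filt} for $\bt$.

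Put $a=b+A+2$ and $\ba=(a,\dots,a)\in\NN^I$. Let $y\in L$ be the $n$-th component
of $z_\ba$, and put
\[ \psi(\bk)=v_n(T^\bk y)-\bt'\cdot(\bk/Q-\ba),\qquad\bk\in\NN^d. \]
The estimates below hold for most $n$, uniformly for $\bl$, $\bk/Q$ and $s$ in any
given bounded set. By def.~\ref{defet} we have $\psi(Q\ba)\to0$, and
$\psi(Q\bl)\to\infty$ if $l_i>a$ for some $i\in I$. For the other $\bl$,
\begin{equation}\label{tent}
\psi(Q\bl)\geq|\ba-\bl_I|+\tfrac\eta2|\bl_J|-A-1 .
\end{equation}

By \eqref{comm}, $[T_i^Q,T_j]\in F^{p^\kappa\eta/2p}$. Choose $\kappa_0$ such that
$p^{\kappa_0}\eta/2p\geq a+2b$. If $\bk=Q\bl+\br$ with $0\leq r_i<Q$, we get
\[ T^\bk\equiv T^\br T^{Q\bl}\pmod{F^{\bt'\cdot\bk/Q+a}} . \]
By successive approximation, $F^s$ lies in the left ideal generated by the
$T^{Q\bl}$ with $\bt'\cdot\bl\geq s-b$. A bounded set of $\bl$ suffices to generate
this ideal. Hence $v_n(\mu y)\geq s-\bt'\cdot\ba-b-A-1$ for $\mu\in F^s$, and so
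\[ \psi(Q\bl+\br)\geq\min(\psi(Q\bl)-b,\,1). \]
With \eqref{tent}, this shows that $\psi(\bk)\geq1$ unless $\bl$ belongs to a fixed
finite set, on which $1\leq l_i\leq a$ for all $i\in I$. Let $\bk^*$ minimize
$\psi$ among these exceptional $\bk$. Then $\psi(\bk^*)\leq\psi(Q\ba)\leq1/2$.

\emph{Step 2: an eigenvector.} We now use the valuation $\nu v=\nu\eps_n\cdot v_n$,
and put $\pi_n=\pi^{1/\nu}$. Multiply $y$ by a power of $\pi$, so that
$\nu v(T^{\bk^*}y)-\bt\cdot\bk^*\to0$. For $\bk/Q$ bounded we then have
\[ \nu v(T^\bk y)-\bt\cdot\bk\geq-o(1), \]
and the left side tends to $\infty$, uniformly, if $k_i\in\{0,(a+1)Q\}$ for some
$i\in I$. A long monomial is a left multiple of a shorter one. So we also have
$\nu v(\mu y)\geq s-o(1)$ if $\mu\in\Lambda$ has filtration $\geq s$ for $\bt$ and
$s/Q$ is bounded.

Adjoin Gauss variables $X_i$ for $i\in I$, and put $\lambda_i=\pi_n^{t_i}X_i$. Let
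\[ x=\sum\lambda^{-\bk_I}\,T^\bk y , \]
where $\bk_J=\bk_J^*$ and $0\leq k_i<(a+1)Q$ for $i\in I$. In the ultraproduct for
the valuations $\nu_nv$ we have $v(x)=v_\bt(x)=0$, and so $v_\bt(x^{-1})=0$. For
$i\in I$, the sum $(T_i-\lambda_i)x$ telescopes up to the differences
$T_iT^\bk-T^{\bk+\one_i}$, and its boundary terms vanish in the ultraproduct.
Lem.~\ref{filt} therefore gives $v_\bt((T_i-\lambda_i)x)\geq t_i+\sigma(\bt)$.

Let $E$ be the ultraproduct of the $(L,\nu_nv)$, a field of characteristic $p$.
By \eqref{zbound} and \eqref{zrel}, the elements $z'_\bk=z_\bk(x)$ of $E$ satisfy
\[ v_\bt(z'_\bk)\geq-\bt\cdot\bk,\qquad
v_\bt(T_iz'_\bk-z'_{\bk-\one_i})\geq-\bt\cdot\bk+t_i+\sigma(\bt). \]

\emph{Step 3: back to $L$.} Put $\pi_E=(\pi_n)_n$. As $\theta>1$, the orbit map of
$\pi_E^{\delta+\eps|\bk|}z'_\bk$ belongs to $\CC_{\eps\bw}(E)$. If $\theta$ is close
enough to $1$, these orbit maps, for $|\bk|\leq m$, have positive valuation and
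satisfy the required congruences with strict inequalities.

Discard their coefficients of valuation $>1$. By \eqref{shift}, invariance under
$g_1,\dots,g_d$ modulo $\pi_E^{1/2}$ and the required congruences now follow from
finitely many strict inequalities. These hold at some index $n$. We obtain
functions with coefficients in $\OO_L$, for the weight $\eps\bw/\nu$, which are
invariant modulo $\pi^{1/2\nu}$. Finally we raise all their coefficients $f_\bk$ to
the power $\nu$. By the last point of \S\ref{ssfun}, this gives the $\zeta_\bk$.
\end{proof}

\subsection{Absence of generic eigenvectors}

\begin{prop}\label{noeigen}
Fix a limit, let $K$ be $L$ or $L_X$, and let $j\in J$. Let $x$ be an analytic
element of the limit field of $K_{X'}$. Let $a$ be a sequence of powers of $\pi$,
with $0<v(a)<\infty$ in that field. If $T_ix=0$ for $i\in I$ and $T_jx=aX'x$, then
$x=0$.
\end{prop}

\begin{proof}
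Suppose that $x\neq0$, and put $z'_m=z_m(x)$, using the variable $X'$. These
elements of the limit field of $L$ are fixed by $g_i$ for $i\in I$, and
$T_jz'_m=z'_{m-1}$. By \eqref{zbound}, $v_{\eta'}(z'_m)\geq-mv(a)-O(1)$ for some
$\eta'>0$, which we take smaller than all the entries of $\bw$.

Apply prop.~\ref{coord} at each index $n$, with $m=n$ and $\delta=\eps_n$, and
evaluate at $1$. After rescaling, we get elements $z_\bk$ of the same limit field
with $z_0=1$, with $T_iz_\bk=z_{\bk-\one_i}$ for $i\in I$, and with
$v_\bw(z_\bk)\geq-1-|\bk|$. Let $q$ be a power of $p$ such that $qw_j>v(a)$. We
have $v_{q\bw}(z_\bk^q)=qv_\bw(z_\bk)$, so the series
\[ \tilde z_\bk=\sum_{m\geq0}z'_m\cdot(-g_j^{-1}T_j)^m(z_\bk^q) \]
converges, and $v_{\eta'}(\tilde z_\bk)\geq-q|\bk|-O(1)$.

The formula $T_j(yy')=T_j(y)g_j(y')+yT_j(y')$ shows that $T_j\tilde z_\bk=0$. Also
$\tilde z_0=1$, and $T_i\tilde z_\bk=\tilde z_{\bk-\one_i}$ for $i\in I$. The
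products $\tilde z_\bk z'_m$ then show that $I\cup\{j\}$ is \'etale. This
contradicts the maximality of $I$.
\end{proof}

\section{Tate directions}\label{sectate}

In this section we invert $T_j-\lambda$ for $j\in J$ and $\lambda$ generic. The
field $K$ is $L$ or $L_X$. Given $\kappa$ and $\eps$, we take $\eps$ as the unit of
valuation. We put $\varpi=\pi^\eps$ and $\CC(K)=\CC_{\eps\bw}(K)$, and for
$f\in\CC(K)$,
\[ V(f)=v_{\eps\bw}(f)/\eps,\qquad\pr(f)=\inf_{g\in G_\kappa}V(g*f-f),\qquad
\hor(f)=\min_{i\in I}V(S_if). \]
We call $\pr(f)$ the \emph{precision} of $f$. The $S_i$ do not decrease it, and
$g(f(1))-(gf)(1)$ has valuation $\geq\eps\pr(f)$. We have
$\pr(ff')\geq\min(\pr f+Vf',\,Vf+\pr f')$. If $c,s\geq0$, $V(f)\geq-c$ and
$\pr(f)\geq s$, then
\begin{equation}\label{frob}
\pr(f^p)\geq\min(ps,\ s+1/\eps-pc).
\end{equation}
These two inequalities also hold with $\hor$ in place of $\pr$. For $j\in J$, let
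$\phi_j$ be the operator $T_j-\varpi^{2w_j}X$ on $\CC(L_X)$.

\subsection{A priori estimates}

\begin{prop}\label{apriori}
There is an integer $C$ such that the following holds if $\kappa,1/\eps\geq C$.

{\rm (i)} If $f\in\CC(K)$, then $V(f)\geq\min(v(f(1))/\eps,\pr f,\hor f)-C$.

{\rm (ii)} If $f\in\CC(L_X)$ and $j\in J$, then
$V(f)\geq\min(V(\phi_jf),\pr f,\hor f)-C$.
\end{prop}

\begin{proof}
If (i) fails, there are a limit and functions $f=f_n$ with $0\leq V(f)\leq1$, for
which $v(f(1))/\eps$, $\pr f$ and $\hor f$ tend to $\infty$. Choose $\bk=\bk_n$
such that $v((S^\bk f)(1))\leq\eps$. The $S_i$ commute modulo $\varpi^{\sigma/\eps}$,
so $\pr$ and $\hor$ also tend to $\infty$ on $S^\bl f$, uniformly in $\bl$.

Apply the factors $S_d^{k_d},\dots,S_1^{k_1}$ to $f$ one after the other. We find
a function $y=S^\bl f$, an index $j$ and integers $m=m_n\geq1$ such that, in the
limit field, $y(1)=0$ and $(S_j^my)(1)\neq0$. As $\hor y\to\infty$, we have
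$j\in J$. Put $\delta=w_j/2m$ and $M=nm$, and let
\[ x=\sum_{i=0}^M\varpi^{\delta i}X'^{M-i}S_j^iy\in\CC(K_{X'}). \]
Then $(\varpi^\delta S_j-X')x=\varpi^{\delta(M+1)}S_j^{M+1}y-X'^{M+1}y$, and the
value of the right side at $1$ vanishes in the limit. So $x(1)$ is a nonzero
analytic element of the limit field, killed by $T_i$ for $i\in I$ and by
$T_j-\varpi^{w_j-\delta}X'$. This contradicts prop.~\ref{noeigen}.

If (ii) fails, there are likewise $f_n$ with $0\leq V(f)\leq1$, for which
$V(\phi_jf)$, $\pr f$ and $\hor f$ tend to $\infty$. By (i), $f(1)$ is nonzero in
the limit field, and this again contradicts prop.~\ref{noeigen}.
\end{proof}

\subsection{The fields $\FF_s$}
Fix a limit, and a sequence $s=(s_n)$ with $s_n\to\infty$ and
$s_n\leq1/(2\eps_n)$. In the ultraproduct of the rings $(\CC(K),V)$, consider the
elements that have a representative with
\[ \hor(f_n)\to\infty\qquad\text{and}\qquad\pr(f_n)\geq s_n-O(1). \]
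They form a subring $\FF_s^\circ$ of characteristic $p$, on which the $g_i$ act and
commute. Let $\FF_s=\FF_s(K)$ be its closure. Put $v(f)=\lim v(f_n(1))/\eps_n$. By
prop.~\ref{apriori} we have $V\leq v\leq V+C$ on $\FF_s$. So $v$ is a
multiplicative valuation, invariant under the $g_i$, for which $\FF_s$ is complete.

Fix a power $\ell$ of $p$ such that $\ell\min w_i\geq C+1$. Since
$g_i^\ell-1=T_i^\ell$, we have
\begin{equation}\label{contract}
v(g_i^\ell f-f)\geq v(f)+1\qquad(f\in\FF_s,\ 1\leq i\leq d).
\end{equation}

\begin{prop}\label{degree}
The ring $\FF_s$ is a field, and $[\FF_s:\FF_s^p]\leq p^{r_K}$. If $s'$ is another
such sequence, with $s\leq s'\leq2s$, then $\FF_s^p\subset\FF_{s'}\subset\FF_s$.
\end{prop}

\begin{proof}
The last assertion follows from \eqref{frob}.

Let $f\in\FF_s^\circ$ be nonzero. After scaling we may assume that $v(f)=0$. Let
$f_1$ be the product of the $g_1^{a_1}\cdots g_d^{a_d}f$ for $0\leq a_i<\ell$. By
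\eqref{contract}, $v(T_if_1)\geq1$ for all $i$. If $q$ is a large power of $p$,
then $f_2=f_1^q$ satisfies $V(S_if_2)\geq q-C-1>0$ for all $i$. For most $n$, the
function $f_2$ is thus the sum of the constant $f_2(1)$ and a smaller function. It
is invertible, and its inverse defines an element of $\FF_s^\circ$. As $f$ divides
$f_2$, the ring $\FF_s^\circ$ is a field, and so is its completion.

Let $u_1,\dots,u_m\in\FF_s$ be linearly independent over the complete field
$\FF_s^p$. This is an open condition, so we may take them in $\FF_s^\circ$. After
scaling, they have representatives with $V\geq0$, $\pr\geq s_n$ and
$\hor\geq h_n$, where $h_n\to\infty$. By equivalence of norms, there is $c>0$ such
that $v(\sum u_ay_a^p)<c$ whenever $y_a\in\FF_s$ and $\min v(y_a)\leq1$.

Put $c'=c+pC$, and let $\Sigma_n$ be the set of $f\in\CC(K)$ such that
\[ v(f(1))\geq0,\qquad\pr f\geq s_n-c',\qquad\hor f\geq h_n-c'. \]
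For most $n$, prop.~\ref{apriori} gives $V\geq-C$ on $\Sigma_n$. So any sequence of
elements of the $\Sigma_n$ defines an element of $\FF_s$. It follows that, for
most $n$, we have $v(x(1))\leq c\eps_n$ for \emph{all} $x=\sum u_af_a^p$ with
$f_a\in\Sigma_n$ and $\min v(f_a(1))\leq\eps_n$.

By \eqref{frob}, for most $n$ we have $\pr(f_a^p)\geq s_n$ and
$\hor(f_a^p)\geq h_n$. Hence $\pr x\geq s_n-pC$ and $\hor x\geq h_n-pC$. Therefore
$bx\in\Sigma_n$ for every $b\in K^G$ with $v(bx(1))\geq0$. Lem.~\ref{count},
applied to the values at $1$ for one such $n$, gives $m\leq p^{r_K}$.
\end{proof}

\begin{coro}\label{surj}
For every $N$ there is $N'$ with the following property. Suppose that
$\kappa,1/\eps\geq N'$ and $N'\leq s\leq1/(2\eps)$, and let $j\in J$. If
$y\in\CC(L_X)$ satisfies $V(y)\geq0$, $\hor y\geq N'$ and $\pr y\geq s$, then there
is $x\in\CC(L_X)$ such that
\[ V(\phi_jx-y)\geq N,\qquad\hor x\geq N,\qquad\pr x\geq s-N'. \]
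\end{coro}

\begin{proof}
A sequence of counterexamples with $N'\to\infty$ would give a limit, and an element
of $\FF=\FF_s(L_X)$ outside the closure of $\phi_j(\FF_s^\circ)$. So it is enough
to show that $\phi=\phi_j^\ell$ is surjective on $\FF$. We have
$\phi=g_j^\ell-1-\lambda$, where $\lambda=(\varpi^{2w_j}X)^\ell$. By
prop.~\ref{apriori}, there is $c$ such that $v(\phi f)\leq v(f)+c$ on $\FF$.

Let $q>c+1$ be a power of $p$. By prop.~\ref{degree}, $\FF$ has finite dimension
over the complete field $\FF^q$. Choose a basis $(e_a)$ such that
$v(\sum c_ae_a)\leq\min v(c_ae_a)+1$ for $c_a\in\FF^q$. Let $\phi_0$ be the
$\FF^q$-linear map that agrees with $\phi$ on this basis. Then
\[ (\phi-\phi_0)\Big(\sum c_ae_a\Big)=\sum(g_j^\ell c_a-c_a)\,g_j^\ell(e_a), \]
so $\phi-\phi_0$ increases valuations by at least $q-1$, by \eqref{contract}. Hence
$v(\phi_0f)\leq v(f)+c$. The linear map $\phi_0$ is thus injective, and therefore
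bijective. Finally $\phi_0^{-1}(\phi-\phi_0)$ is a contraction, so $\phi$ is
bijective.
\end{proof}

\section{Acyclicity at a fixed radius}\label{secone}

In this section we prove th.~\ref{onescale}. We keep the notation of
\S\ref{sectate}, and we take $\kappa$ and $1/\eps$ large. For $t\leq s$, let
$R_{s,t}(K)$ be the ring of classes modulo $\varpi^t$ of the $f\in\CC(K)$ with
$V(f)\geq0$ and $\pr f\geq s$. Here two functions are identified if their
difference has $V\geq t$. This ring is stable under the $S_i$, and it decreases
when $s$ increases. We omit $K$ if $K=L$, and we put $R_s=R_{s,s}$. Thus
$R(\eps\bw)=R_{1/(2\eps)}$. For $t\leq t'\leq s$ there is an exact sequence
\begin{equation}\label{exact}
0\to R_{s-t,t'-t}\xrightarrow{\varpi^t}R_{s,t'}\to R_{s,t}\to0 .
\end{equation}
A superscript $h$ denotes the common kernel of the $S_i$ for $i\in I$.

\subsection{Expansion in the \'etale directions}

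\begin{lemm}\label{expand}
Let $M=R_{s,t}$, with $t\leq s\leq1/(2\eps)$ and $t\leq\sigma(\eps\bw)/\eps$.

{\rm (i)} As an $R(\eps\bw)$-module, $M$ is almost generated by $M^h$.

{\rm (ii)} The Koszul cohomology of $(S_i)_{i\in I}$ on $M$ is almost zero in
positive degrees.

{\rm (iii)} If $t_0\leq t$, then $M^h\to R_{s,t_0}^h$ is almost surjective.
\end{lemm}

\begin{proof}
On $M$ the $S_i$ are shifts, so they commute and are locally nilpotent. Let $M_a$
be the common kernel of the $S^\bk$ with $\bk\in\NN^I$ and $|\bk|>a$. Let
$D_a=\bigoplus_{|\bk|\leq a}M^he_\bk$, with $S_ie_\bk=e_{\bk-\one_i}$.

Take $\zeta_\bk$ as in prop.~\ref{coord}. For $a\leq m$, the rule
$e_\bk\mapsto\zeta_\bk$ defines a map $D_a\to M_a$ that commutes with the $S_i$ for
$i\in I$. The $S^\bk$ with $|\bk|=a$ embed $M_a/M_{a-1}$ in $D_a/D_{a-1}$, and the
composite endomorphism of $D_a/D_{a-1}$ is $\pi^\delta$. So $\pi^{(m+1)\delta}$
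kills the kernel and the cokernel of $D_a\to M_a$.

As $\delta$ can be chosen arbitrarily small once $m$ is given, we get (i). We also
get (ii), because a Koszul cocycle of positive degree with values in $D_{m-1}$ is a
coboundary in $D_m$. Finally (iii) follows from \eqref{exact} and from (ii) for
$R_{s-t_0,t-t_0}$.
\end{proof}

\subsection{Jumps of the precision}
We now fix
\[ c=d(2C+1)+1,\qquad N=2c+1,\qquad u_i=N\ \ (i\in I),\qquad u_j=2w_j\ \ (j\in J). \]
We also put $r=2r_L+2$.

\begin{prop}\label{jumps}
If $N'$ is large enough and $\kappa,1/\eps\geq N'$, then there is no sequence
$s_0<\dots<s_r\leq\min(2s_0,1/(2\eps))$ such that $s_{i+1}-s_i\geq N'$ and
$R_{s_i,N}\neq R_{s_{i+1},N}$ for all $i<r$.
\end{prop}

\begin{proof}
Otherwise we get a limit and sequences $s_0,\dots,s_r$ whose successive differences
tend to $\infty$. Fix $i\leq r-2$. For each $n$, take $f$ with $V(f)\geq0$ and
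$\pr f\geq s_i$, whose class is not in $R_{s_{i+1},N}$. Put
$t=\min(s_i,\sigma/\eps)$, which tends to $\infty$. By lem.~\ref{expand} we can
write $\varpi f\equiv\sum\zeta_ay_a$ modulo $\varpi^t$, where all the functions have
$V\geq0$, and
\[ \pr\zeta_a\geq1/(2\eps),\qquad\pr y_a\geq s_i,\qquad\hor y_a\geq t. \]
By the choice of $f$, one of the $y_a$ is not congruent modulo $\varpi^{N+1}$ to a
function of precision $\geq s_{i+1}+1$. As $n$ varies, these $y_a$ define an element
of $\FF_{s_i}(L)$ that is not in $\FF_{s_{i+2}}(L)$.

We thus have $r_L+1$ strict inclusions of fields
\[ \FF_{s_0}\supsetneq\FF_{s_2}\supsetneq\dots\supsetneq\FF_{s_r}\supset\FF_{s_0}^p . \]
Each of them has degree at least $p$. This contradicts prop.~\ref{degree}.
\end{proof}

We fix a multiple $N'$ of $N$ for which cor.~\ref{surj} and prop.~\ref{jumps} hold.
From now on $\kappa$ and $1/\eps$ are so large that the preceding results apply,
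and that $\sigma(\eps\bw)$ and $\sigma(\eps\bu)$ are at least $N'\eps$.

\begin{prop}\label{plateau}
If $2N'\leq s\leq1/(2\eps)$ and $R_{s,N}=R_{s-N',N}$, then $M=R_{s,N}$ is
$(\eps\bu,c\eps)$-acyclic.
\end{prop}

\begin{proof}
Let $D=\oo[X^{\pm1}]/\oo[X]$. Then $Z=\CC_{\eps\bu}\otimes M$ is the tensor product
of $M$ with $d$ copies of $D$, with variables $X_1,\dots,X_d$. The element $g_i$
acts on $Z$ by $(1+\varpi^{u_i}X_i)^{-1}(1+T_i)$, where $T_i$ acts on $M$. Each
$g_i-1$ is divisible by $\varpi^{w_i}$, so lem.~\ref{koszul} applies. Since
$\varpi^N=0$ on $Z$, the cohomology of $Z$ is the Koszul cohomology of the operators
\[ \varpi S_i\ \ (i\in I),\qquad\phi_j=T_j-\varpi^{2w_j}X_j\ \ (j\in J). \]
There are maps in both directions between this complex and the one in which
$\varpi S_i$ is replaced by $S_i$, and their composite is $\varpi^{|I|}$. By
lem.~\ref{expand}, the second complex is almost quasi-isomorphic to the Koszul
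complex of the $\phi_j$ on $M^h\otimes D^{\otimes d}$.

By lem.~\ref{sections}, it now suffices to construct, for each $j\in J$, an
endomorphism $\psi$ of $M^h\otimes D$ that commutes with all the $T_i$ and
satisfies $\phi_j\psi=\varpi^{2C+1}$.

Put $\tilde M=R_{s-N',N}(L_X)^h$. By prop.~\ref{apriori}, the kernel of $\phi_j$ on
$\tilde M$ is killed by $\varpi^C$. Let $y\in M^h\otimes D$, viewed as an element of
$X^{-1}M^h[X^{-1}]$. By (iii) of lem.~\ref{expand}, $\varpi y$ has a representative
with $V\geq0$, $\pr\geq s$ and $\hor\geq N'$. Cor.~\ref{surj} gives an approximate
preimage of it under $\phi_j$, and this preimage has $V\geq-C$ by
prop.~\ref{apriori}. So there is $x\in\tilde M$ with $\phi_jx=\varpi^{C+1}y$, and
$\varpi^Cx$ depends only on $y$.

Let $\psi(y)$ be the polar part of the expansion of $\varpi^Cx$ in powers of $X$.
By \S\ref{ssgauss}, it has finitely many nonzero coefficients, and they lie in
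$R_{s-N',N}^h=M^h$. We have $\phi_j\psi(y)=\varpi^{2C+1}y$. The uniqueness of
$\varpi^Cx$ shows that $\psi$ is $\oo$-linear and commutes with the $T_i$.
\end{proof}

\begin{proof}[Proof of th.~\ref{onescale}]
Consider the intervals $[aN',(a+1)N']$, with $a\geq1$, that are contained in
$[0,1/(2\eps)]$. Call such an interval \emph{good} if $s\mapsto R_{s,N}$ is constant
on it, and \emph{bad} otherwise. By prop.~\ref{jumps}, each range
$[2^eN',2^{e+1}N']$ contains fewer than $r$ bad intervals. So there are
$O(\log(1/\eps))$ bad intervals in all. We can therefore cut $[0,1/(2\eps)]$ into
$O(\log(1/\eps))$ segments $[s',s]$, each of which either has length $\leq N'$ or is
a union of good intervals.

By \eqref{exact}, $R(\eps\bw)$ is a successive extension of the corresponding
modules $R_{s,s-s'}$. Those of the first kind are killed by $\varpi^{N'}$. It remains
to show that those of the second kind are $(\eps\bu,2c\eps)$-acyclic.

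Write $s-s'=mN$, and put $M_a=R_{s,aN}$ for $a\leq m$. Let $f$ satisfy $V(f)\geq0$
and $\pr f\geq s-aN$, with $a<m$. As $R_{s-aN,N}=R_{s,N}$, we can write
$f=f'+\varpi^Nf''$, where $f'$ and $f''$ have $V\geq0$, and where $\pr f'\geq s$ and
$\pr f''\geq s-(a+1)N$. By iteration, $R_{s-aN,(m-a)N}=M_{m-a}$. So \eqref{exact}
gives exact sequences
\[ 0\to M_{m-1}\to M_m\to M_1\to0,\qquad0\to M_1\to M_m\to M_{m-1}\to0, \]
and the composite $M_m\to M_{m-1}\to M_m$ is $\varpi^N$.

The module $M_1$ is $(\eps\bu,c\eps)$-acyclic by prop.~\ref{plateau}. Let $q\geq1$
and $H=H^q(G_\kappa,\CC_{\eps\bu}\otimes M_m)$. The two long exact sequences give
$\varpi^{2c}H\subset\varpi^NH$. Since $N>2c$ and $H$ is killed by $\pi$, we get
$\varpi^{2c}H=0$.
\end{proof}

\section{An example in infinite dimension}\label{secex}

In this section we prove th.~\ref{thB}. For $j\geq1$, choose $a_j\in\Cp$ with
$v(a_j)=1/j$. Let $L$ be the completion, for the Gauss valuation, of the field of
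rational functions over $\Cp$ in variables $e_{j,i}$, where $j\geq1$ and $i\geq0$.
Put
\[ \gamma(e_{j,i})=e_{j,i}+a_je_{j,i+1},\qquad T=\gamma-1 . \]
On the closed subfield generated by the $e_{j,i}$ with $j\leq n$, we have
$v(Tx)\geq v(x)+1/n$. So $\gamma$ generates a continuous action of $\Zp$ on $L$, and
$L^\la$ is dense in $L$.

\begin{lemm}\label{noz}
We have $v(Tz-1)\leq0$ for every $z\in L_X$.
\end{lemm}

\begin{proof}
Taking the constant term in $X$ and approximating, we may assume that $z$ is a
rational function of the $e_{j,i}$ with $j\leq n$ and $i<n$. Choose
$b_0,\dots,b_n\in\OO_{\Cp}$ with distinct residues. Define variables $x_{j,l}$ by
\[ e_{j,i}=\sum_{l=0}^nb_l^i\,x_{j,l}\qquad(j\leq n,\ i\leq n). \]
The Vandermonde determinant is a unit, so $v$ is also the Gauss valuation in the
$x_{j,l}$. The automorphism $\gamma':x_{j,l}\mapsto(1+a_jb_l)x_{j,l}$ agrees with
$\gamma$ on the $e_{j,i}$ with $i<n$, hence on $z$. The iterated constant term in the
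$x_{j,l}$ is invariant under $\gamma'$ and does not decrease valuations. It sends
$Tz-1$ to $-1$.
\end{proof}

\begin{lemm}\label{notsum}
Let $A_w$ be the Banach space of the $x\in L$ with $v_w(x)>-\infty$. If $w>1/j$, then
$e_{j,0}\notin A_w+TL$.
\end{lemm}

\begin{proof}
Define $\Delta:L\to L\langle X\rangle$ by
$\Delta f=\sum_i(\partial f/\partial e_{j,i})X^i$. The chain rule gives
$\Delta T=\tilde T\Delta$, where $\tilde T=(1+a_jX)\gamma-1$.

We claim that $v(\tilde Tf)\leq v(f)+1/j$ for all nonzero $f\in L\langle X\rangle$.
If not, $(1+a_jX)\gamma(f)/f=1+e$ with $v(e)>v(a_j)$. Taking logarithmic derivatives
in $X$, we find that $z=-f'/(a_jf)$ satisfies $v(Tz-1)>0$. This contradicts
lem.~\ref{noz}.

The claim implies that $\Delta$ vanishes on $A_w$. If $e_{j,0}=x+Ty$ with
$x\in A_w$, we get $1=\tilde T\Delta y$. Setting $X=0$ gives
$1=T(\partial y/\partial e_{j,0})$, which again contradicts lem.~\ref{noz}.
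\end{proof}

\begin{proof}[Proof of th.~\ref{thB}]
By lem.~\ref{notsum} and the open mapping theorem, each $A_{1/n}+TL$ is meagre in
$L$. Their union is $L^\la+TL$, so there is $c\in L$ outside it. We may assume that
$v(c)\geq2$. Let $W=Le$, with $\gamma(e)=\exp(c)e$.

Suppose that $fe$ is a nonzero locally analytic vector. As $L^\la$ is dense, we may
assume that $v(f-1)\geq2$. We have $W^\la=L^\la\cdot fe$ by \cite[prop.~2.3]{BC16}.
So $\gamma(fe)/fe=\exp(c+T\log f)$ is locally analytic, and so is its logarithm. This
contradicts the choice of $c$.
\end{proof}

\end{document}
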